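\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}\newcommand{\ii}{\mathrm i}\newcommand{\one}{\mathbf 1}
\newcommand{\Ot}{\widetilde{\mathcal O}}\newcommand{\go}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}\newcommand{\cU}{\mathcal U}\newcommand{\sM}{\mathsf M}
\newcommand{\om}{\omega\cdot\p_\theta}\newcommand{\ve}{\varepsilon}
\newcommand{\moy}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rel}{Re}\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\id}{Id}

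\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\newtheorem{assumption}{Assumption}

\title{Quasi-periodic soliton trains with long wavelength\\ in generalized Korteweg--de Vries equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider generalized Korteweg--de Vries equations with an arbitrary analytic nonlinearity, on a long circle carrying $N$ copies of a stable solitary wave. We show that almost every orbit of the periodic Toda lattice is followed, for all times, by the pulses of an exact solution. These solutions are quasi-periodic and linearly stable. They are not small, and the equation is not assumed to be close to an integrable one. For the quartic equation, whose solitons interact inelastically on the line, they describe solitons that keep interacting forever without any loss. The proof combines an expansion of the train to all orders, a quantization rule for the radiation trapped on the circle, and a Newton scheme whose losses are polynomial in the size of the data.
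\end{abstract}

\tableofcontents

\section{Introduction}

A periodic traveling wave of long wavelength is a train of solitary waves. This paper is about what such a train can do, over an infinite time, when its pulses are allowed to move with respect to one another. Background on the stability of periodic waves in Hamiltonian PDEs may be found in \cite{KP13,BMR16}.

When all pulses are forced to move together, that is, under co-periodic perturbations, a long single-pulse wave inherits the stability properties of its solitary wave \cite{BMR20}. In contrast, Courant \cite{C26} proves that a long wave with one bright and one dark pulse per period is spectrally unstable even when both pulses are stable. He suggests that the cause is a loss of synchronization between the pulses. The formal theory of this relative motion goes back at least to Gorshkov and Ostrovsky \cite{GO81}. Neighboring pulses exert exponential forces on each other, so that a train of identical stable pulses should behave as a Toda lattice. On a circle, the pulses should then move quasi-periodically and display recurrences, like those observed by Zabusky and Kruskal \cite{ZK65} for the integrable KdV equation.

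Without integrability, there are good reasons to doubt that this picture can last. On a cell containing $N\ge2$ pulses the periodic wave is not a constrained minimizer of the energy. For KdV, the stability results that go beyond co-periodic perturbations \cite{DK10,BdR26} use an additional conservation law. On the line, the exponential interaction of two solitons of nearly equal speeds has been justified in \cite{Mi03,MM11,N17,J18}, but Martel and Merle \cite{MM11} also prove that for the quartic equation it is inelastic. On a circle such interactions occur infinitely often, and the radiation cannot escape. The scenario usually put forward is that the defects accumulate until a single soliton remains \cite{ZPSY88}.

We prove that the Toda picture can nevertheless hold forever. For any analytic nonlinearity, any stable solitary wave and any $N$, all the invariant tori of the $N$-particle Toda lattice, except for a set of small measure, persist as linearly stable invariant tori of the PDE when the distance between pulses is large. The difference between the exact solution and the sum of solitary waves carried by the Toda orbit is exponentially small in this distance, uniformly for $t\in\R$.

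The KAM theorems available for equations of KdV type are perturbative at the level of the PDE. They concern either small solutions \cite{BBM16,G17}, or solutions of any size of a small perturbation of the integrable equation \cite{K98,KaP03,BKM21}. Here neither the solution nor the distance to an integrable PDE is small. The integrable object is a finite-dimensional system that appears only in a singular limit. To our knowledge, no KAM theorem was known in this limit. The closest result in spirit is the construction in \cite{HHM23} of time-periodic leapfrogging vortex patches from an orbit of point vortices.

Since no integrable PDE supplies the normal frequencies, we have to find them, and to prove that they are simple and almost insensitive to the positions of the pulses. This is done by gluing the scattering problems of the individual solitary waves, in the spirit of \cite{Ga97,YZ19,C26}. It requires the absence of embedded eigenvalues for one solitary wave. This property is known for powers and for a large class of nonlinearities \cite{PW94,Ma06,MM08}, and we include a short proof that covers our setting. The other tools are adapted from existing ones: the change of frame of Staffilani \cite{S97}, the adiabatic iteration of linear theory \cite{Ne93}, and Newton schemes that correct a torus and its Floquet frame simultaneously \cite{LV11}.

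Section~\ref{s:main} contains the framework and the main result. In Section~\ref{s:approx} we build approximate solutions to any order. Section~\ref{s:spec} describes the spectrum of a train whose pulses are frozen. In Section~\ref{s:red} we reduce the linearized equation to constant coefficients and conclude. The Newton scheme is in Appendix~\ref{s:kam}.

\section{Framework and main results}\label{s:main}

\subsection{Equations and solitary waves}

We study the scalar equations of \cite{BMR16,BMR20,C26} with constant capillarity,
\begin{equation}\label{gkdv}\tag{gKdV}
\p_tu+\p_x\left(\p_x^2u+f(u)\right)=0 .
\end{equation}
By an affine change of $u$, a change of frame and a scaling, any solitary wave homoclinic to a saddle, bright or dark, can be turned into a positive one with endstate $0$ and speed $1$, and $f$ can be normalized as follows.

\begin{assumption}\label{hyp}
The function $f$ is real analytic on an open interval containing $[0,v^s]$, where $v^s>0$, and $f(0)=f'(0)=0$. We set $F(v)=\int_0^vf$.
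\begin{itemize}
\item The potential $F(v)-v^2/2$ is negative on $(0,v^s)$ and has a simple zero at $v^s$. For $c$ close to $1$, we denote by $Q_c$ the corresponding even, positive, decaying solution of $Q_c''-cQ_c+f(Q_c)=0$, and $Q=Q_1$.
\item The wave $Q$ satisfies the stability condition
\[ m:=\frac{d}{dc}\Big|_{c=1}\ \frac12\int_\R Q_c^2\,dx>0 . \]
\end{itemize}
\end{assumption}

The number $m$ is the second derivative of the Boussinesq momentum. Assumption~\ref{hyp} holds for instance for $f(u)=u^p$ with $p=2,3,4$. We define $A>0$ by
\[ Q(x)=Ae^{-|x|}+\go(e^{-2|x|}),\qquad |x|\to\infty . \]

\subsection{The Toda lattice}

We fix $N\ge2$ and set $n=N-1$. Vectors of $\R^N$ are viewed as $N$-periodic sequences, and $\one=(1,\dots,1)$. The relevant lattice is
\begin{equation}\label{toda}\tag{Toda}
m\,\ddot q_j=G_j(q):=2A^2\left(e^{q_{j-1}-q_j}-e^{q_j-q_{j+1}}\right),
\end{equation}
on the phase space $\mathcal P=\{(q,p)\in\R^{2N};\ \sum q_j=\sum p_j=0\}$, where $p=\dot q$. We use the following result of Henrici and Kappeler; see \cite{HK08} and \cite[Theorems~1.1 and~1.2]{HK09}.

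\begin{theorem}\label{t:HK}
An open subset of full measure of $\mathcal P$ carries real analytic action-angle variables $(\theta,I)\in\T^n\times(0,\infty)^n$ for \eqref{toda}. The actions depend only on the periodic and antiperiodic spectra of Flaschka's Jacobi matrix. The Hessian of the Hamiltonian with respect to $I$ is everywhere positive definite.
\end{theorem}

Thus the frequency map $I\mapsto\nu$ is a diffeomorphism onto an open set $\mathcal N\subset\R^n$, and we label the tori by $\nu\in\mathcal N$. The reflection $(q_j,p_j)\mapsto(-q_{1-j},p_{1-j})$ reverses the flow and only relabels the sites of the Jacobi matrix. It therefore preserves each torus and acts on it by $\theta\mapsto\theta_*(\nu)-\theta$. Shifting the angles, locally in $\nu$, we obtain an analytic parametrization $(q^0,p^0)(\theta,\nu)$ with
\begin{equation}\label{e:rev}
p^0=\nu\cdot\p_\theta q^0,\qquad m(\nu\cdot\p_\theta)^2q^0=G(q^0),\qquad q^0_{1-j}(-\theta,\nu)=-q^0_j(\theta,\nu).
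\end{equation}
For a compact set $\cK\subset\mathcal N$ and $\gamma>0$, we set
\[ \cK_\gamma=\{\nu\in\cK;\ |\nu\cdot k|\ge\gamma|k|^{-n}\text{ for all }k\in\Z^n\setminus\{0\}\}. \]
The measure of $\cK\setminus\cK_\gamma$ tends to $0$ with $\gamma$.

\subsection{Main result and strategy of proof}

We denote by $L$ the mean distance between pulses and we set
\[ \T_L=\R/NL\Z,\qquad \delta=e^{-L/2}. \]

\begin{theorem}\label{t:main}
Under Assumption~\ref{hyp}, let $N\ge2$, let $\cK\subset\mathcal N$ be compact and let $\gamma>0$. There are $L_0$ and $C$ such that, for every $L\ge L_0$, there is a Borel set $\mathcal C_L\subset\cK_\gamma$ with $|\cK_\gamma\setminus\mathcal C_L|\le e^{-L/2}$ and with the following property. For every solution $q$ of \eqref{toda} lying on a torus of frequency $\nu\in\mathcal C_L$, there is a smooth solution $u$ of \eqref{gkdv} on $\R\times\T_L$ such that:
\begin{enumerate}[label=\roman*)]
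\item $u$ is quasi-periodic, namely $u(t,x)=U_\infty(\theta_0+\delta\nu t,x-ct)$ with $U_\infty\in C^\infty(\T^n\times\T_L)$ and $|c-1|\le\delta^2$;
\item its pulses follow $q$ for all times,
\[ \sup_{t\in\R}\Big\|u(t,\cdot+ct)-\sum_{j\in\Z}Q\big(\cdot-(j-\tfrac12)L-q_j(\delta t)\big)\Big\|_{H^1(\T_L)}\le L^Ce^{-L/2}; \]
\item $u$ is linearly stable. More precisely, let $\mathcal T(t)$ be the tangent space to the torus, spanned by $\p_xU_\infty$ and the $\p_{\theta_i}U_\infty$ evaluated at $(\theta_0+\delta\nu t,\cdot-ct)$. Every solution $h$ with zero mean of the equation linearized about $u$ satisfies
\[ \sup_{t\in\R}\ \dist_{H^1}\big(h(t),\mathcal T(t)\big)\le C_L\|h(0)\|_{H^1}. \]
\end{enumerate}
\end{theorem}

The excluded measures are summable over integer values of $L$. The Borel--Cantelli lemma and an exhaustion in $(\cK,\gamma)$ give the following statement.

\begin{corollary}
For almost every initial datum in $\mathcal P$, the conclusions i), ii) and iii) hold for the corresponding solution of \eqref{toda} and for every sufficiently large integer $L$.
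\end{corollary}

Let us comment on this result. The equilibrium $q=0$ corresponds to the single-pulse periodic wave of period $L$. The orbit $q$ is not assumed to be small, so our solutions are at a distance of order one from this wave. Seen on the line, they are $N$-phase waves of an equation which in general is not integrable. For $N=2$ they are time-periodic in a moving frame. For $f(u)=u^4$, the scaling symmetry turns them into quasi-periodic solutions on a fixed circle, made of $N$ narrow solitons of arbitrarily large height.

The theorem gives special solutions, and the stability in iii) is linear. We make no claim about the long-time behavior of all nearby data, nor about non-constant capillarities or Euler--Korteweg systems.

\begin{remark}
The restriction to pulses of one polarity is dictated by the lattice. If stable bright and dark pulses are mixed, the computation of Lemma~\ref{l:basic} gives an attractive force on each bright-dark bond. Along a bounded orbit all bonds carry the same mean force, so the polarities must alternate. The potential is then strictly concave and the only bounded orbit is the equilibrium, which corresponds to the unstable two-pulse wave of \cite{C26}. This remark is not used below.
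\end{remark}

The proof rests on the separation of three scales. The pulses oscillate with frequencies of order $\delta$. The radiation has frequencies, and gaps between frequencies, bounded below by a power of $1/L$, which is much larger than $\delta$. This allows us to compute both the torus and its Floquet frame up to an error $\delta^M$, for any $M$, without meeting any resonance with the radiation. These objects have size at most $\delta^{-C}$ with $C$ \emph{independent of $M$}. For $M$ large, Theorem~\ref{t:kam} then removes the error.

\section{Asymptotic expansion of the trains}\label{s:approx}

\subsection{Preparation for the asymptotics}

We fix $\nu_0\in\cK_\gamma$ and a large integer $M$, to be chosen at the end in terms of $N$ only.

\begin{notation}
We write $(u,v)=\int_{\T_L}uv$, without complex conjugation. The spatial mean is $\moy u$, and $\pi u=u-\moy u$. On functions with zero mean, $\p_x^{-1}$ is the primitive with zero mean. The average over $\theta\in\T^n$ is $[g]$.

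We write $a=\Ot(b)$ if $\|a\|\le L^Cb$ for $L$ large. Unless otherwise stated, functions of $x$ are measured in any fixed Sobolev space. The exponent $C$ may depend on this space and on $f,N,\cK,\gamma,M$, but not on $\nu_0$.
\end{notation}

We add to $\theta$ a translation variable $y$, and to $\nu$ a corresponding frequency $\mu$.

\begin{notation}
A \emph{thin domain} is a set of complex points $(\theta,y,\nu,\mu)$ defined by
\[ |\Ima\theta|,\ |\Ima y|,\ |\nu-\nu_0|,\ |\mu|<L^{-C}. \]
Functions of these variables are holomorphic on a thin domain, and estimates are uniform there. We increase $C$ finitely many times without further mention.
\end{notation}

With this convention, Cauchy's inequalities show that derivatives of an $\Ot(b)$ are $\Ot(b)$. We can also invert $\nu\cdot\p_\theta$ approximately. If the current width is $L^{-C}$, we set
\[ \mathcal Ig=\sum_{0<|k|\le L^{C+2}}(\ii\nu\cdot k)^{-1}g_k\,e^{\ii k\cdot\theta}. \]
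On a smaller thin domain these divisors are at least $\gamma|k|^{-n}/2$. Hence, if $g=\Ot(b)$,
\begin{equation}\label{e:I}
\mathcal Ig=\Ot(b),\qquad \nu\cdot\p_\theta\,\mathcal Ig=\mathcal I\,\nu\cdot\p_\theta g=g-[g]+\Ot(e^{-L^2/4}b).
\end{equation}
The last error is smaller than any power of $\delta$.

In the frame of speed $1$, \eqref{gkdv} reads $\p_tu=\p_xE'(u)$ with $E'(u)=-u_{xx}+u-f(u)$. On the line, the kernel of $\cL=-\p_x^2+1-f'(Q)$ is spanned by $Q'$. We introduce the even decaying functions $\widehat Q=\p_cQ_c|_{c=1}$ and $\Gamma=\cL^{-1}f'(Q)$, so that
\[ \cL\widehat Q=-Q,\qquad \cL(1+\Gamma)=1 . \]
The functions $Q$, $\widehat Q$ and $\Gamma$ solve analytic differential equations. They extend holomorphically to a strip, on which $Q=\go(e^{-|x|})$ and $\widehat Q,\Gamma=\go((1+|x|)e^{-|x|})$.

Let $x_j=(j-\frac12)L+q_j$. We denote by $Q_j,\widehat Q_j,\Gamma_j$ the $NL$-periodizations of the translates of $Q,\widehat Q,\Gamma$ by $x_j$, and we set
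\[ W=W(q)=\sum_{j=1}^NQ_j,\qquad \cL_q=-\p_x^2+1-f'(W),\qquad Z_j=\p_xQ_j,\qquad Y_j=\widehat Q_j-\kappa\Big(1+\sum_{i=1}^N\Gamma_i\Big). \]
Here $\kappa=\int\widehat Q\big/(NL+N\int\Gamma)=\go(1/L)$ is chosen so that $\moy{Y_j}=0$. Finally, we let
\[ \sM=m\id+\Big(\kappa\int\widehat Q\Big)\one\one^{\rm T}\ \ge\ m\id . \]

\begin{lemma}\label{l:basic}
For $q$ bounded modulo $\R\one$, with small imaginary part,
\begin{gather}
E'(W)=\Ot(\delta^2),\qquad \cL_qZ_j=\Ot(\delta^2),\qquad \cL_qY_j=-Q_j-\kappa+\Ot(\delta^2),\label{e:b1}\\
(Z_i,Q_j)=\Ot(\delta^2),\qquad (Y_i,Q_j)=\sM_{ij}+\Ot(\delta^2),\qquad (E'(W),Z_j)=-\delta^2G_j(q)+\Ot(\delta^3).\label{e:b2}
\end{gather}
If moreover $q$ is real and $L$ is large, then
\begin{gather}
\|v\|_{H^2}\le C\|\cL_qv\|_{L^2}+C\sum_j|(v,Z_j)|,\label{e:b3}\\
\|v\|_{H^1}^2\le C(\cL_qv,\bar v)+C\sum_j\left(|(v,Z_j)|^2+|(v,Q_j)|^2\right).\label{e:b4}
\end{gather}
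\end{lemma}

\begin{proof}
A product of two decaying profiles centered at different pulses is $\Ot(e^{-L})=\Ot(\delta^2)$. This gives \eqref{e:b1}. It also gives the first two estimates of \eqref{e:b2}, since $\int Q\widehat Q=m$ and $\int(1+\Gamma)Q=-\int\widehat Q$.

Up to $\go(\delta)$, the function $Z_j$ equals $W_x$ on the cell $[(j-1)L,jL]$ and vanishes outside it. Hence
\[ (E'(W),Z_j)=\Big(\tfrac12(W^2-W_x^2)-F(W)\Big)\Big|_{(j-1)L}^{jL}+\Ot(\delta^3). \]
At $x=jL$ we have $W=A\delta(e^{q_j}+e^{-q_{j+1}})+\go(\delta^2)$ and $W_x=A\delta(-e^{q_j}+e^{-q_{j+1}})+\go(\delta^2)$. The boundary term there is $2A^2\delta^2e^{q_j-q_{j+1}}+\go(\delta^3)$, which completes \eqref{e:b2}.

For one pulse on the line, \eqref{e:b3} expresses that $\ker\cL$ is spanned by $Q'$, and \eqref{e:b4} is the classical consequence of $m>0$ \cite{GSS87}. We apply them to $\chi_jv$, where $\sum\chi_j^2=1$, $\chi_j=1$ within distance $L/4$ of $x_j$, and the derivatives of $\chi_j$ are $\go(1/L)$. After summation, the commutator terms and the tails are absorbed in the left-hand sides.
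\end{proof}

\subsection{Approximate solutions to any order}

In this subsection a dot denotes $\nu\cdot\p_\theta+\mu\p_y$. We look for a function $U(\theta,y,x)$ with constant mean such that $\delta\dot U=\p_xE'(U)$, that is,
\[ \Phi(U):=\pi E'(U)-\delta\,\p_x^{-1}\dot U=0 . \]
We use the ansatz
\begin{equation}\label{e:ansatz}
U=W(q)+\delta v,\qquad v=\sum_j\dot q_jY_j+w .
\end{equation}
We call $(q,w)$ \emph{admissible} if it is real at real points, $q-y\one$ does not depend on $y$, $w$ has zero mean and depends on $(y,x)$ only through $x-y$, and
\[ q_{1-j}(-\theta,-y)=-q_j(\theta,y),\qquad w(-\theta,-y,-x)=w(\theta,y,x). \]
Then $U$ is even in $(\theta,y,x)$, $\p_yU=-\p_xU$, and $\moy U=L^{-1}\int Q$.

\begin{proposition}\label{p:approx}
There is an admissible pair with $q=q^0+y\one+\Ot(\delta)$ and $w=\Ot(\delta)$ such that $\Phi(U)=\Ot(\delta^M)$.
\end{proposition}

\begin{proof}
We first expand $\Phi$. We regard $(q,\dot q,\ddot q,w,\dot w)$ as independent complex variables in a bounded set, with $q$ as in Lemma~\ref{l:basic}. Since $\p_x^{-1}\dot W=-\sum\dot q_j\pi Q_j$, \eqref{e:b1} gives
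\[ \Phi=\pi E'(W)+\delta\pi\cL_qw-\tfrac12\delta^2\pi\big(f''(W)v^2\big)-\delta^2\p_x^{-1}\dot v+\Ot(\delta^3), \]
and thus
\[ \delta^{-2}(\Phi,Z_j)=-G_j(q)-\tfrac12(f''(W)v^2,Z_j)+(\dot v,Q_j)+\Ot(\delta). \]
When tested against $Q_j$ or $Z_j$, the functions $W$ and $Y_i$ can be replaced by even functions of $x-x_j$, and $\dot Y_i$ by an odd one, with an error $\Ot(\delta^2)$. So for $w=\dot w=0$ the two scalar products add up to $(\sM\ddot q)_j+\Ot(\delta^2)$. Let $P_q$ be the projection onto $Z^\perp=\{g;\ (g,Z_j)=0\text{ for all }j\}$ along the $Z_j$. It commutes with $\pi$. We have obtained
\begin{equation}\label{e:Phi}
\begin{aligned}
\Phi_1&:=\delta^{-1}P_q\Phi=P_q\pi\cL_qw+\Ot(\delta),\\
\Phi_2&:=\delta^{-2}\big((\Phi,Z_j)\big)_j=\sM\ddot q-G(q)+\Ot(\delta+\|w\|+\|\dot w\|),
\end{aligned}
\end{equation}
where $w$ is measured with two more derivatives than $\Phi_1$. The remainders are holomorphic. So their derivatives in $(q,\dot q,\ddot q)$ obey the same bounds, and their derivatives in $(w,\dot w)$ are respectively $\Ot(\delta)$ and $\Ot(1)$.

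Next we invert the two leading parts. For real $q$, \eqref{e:b1} and \eqref{e:b3} show that the self-adjoint operator $P_q\cL_q$ has a bounded inverse on $Z^\perp$. This inverse maps $1$ to $1+\sum\Gamma_i+\Ot(\delta^2)$, whose mean is $1+\go(1/L)$. Hence $P_q\pi\cL_q$ is invertible on the functions of $Z^\perp$ with zero mean. Its inverse gains two derivatives and is $\Ot(1)$. By a Neumann series this remains true for $|\Ima q|\le L^{-C}$.

Consider now the equation
\begin{equation}\label{e:lintoda}
\sM\ddot h-DG(q^0)h=g,\qquad g=g(\theta),\quad g_{1-j}(-\theta)=-g_j(\theta).
\end{equation}
It splits along $\one$ and $\one^\perp$. The component of $g$ along $\one$ is odd, and we apply $\mathcal I$ to it twice. On $\one^\perp$ we write $(h,\dot h)=D_{\theta,\nu}(q^0,p^0)(h_1,h_2)$. The equation becomes $\dot h_1=h_2+g_1$, $\dot h_2=g_2$, where $g_1$ is even and $g_2$ is odd by \eqref{e:rev}. We take $h_2=\mathcal Ig_2-[g_1]$ and $h_1=\mathcal I(h_2+g_1)$. By \eqref{e:I}, this solves \eqref{e:lintoda} up to a negligible error, with $h=\Ot(\sup|g|)$ of the same symmetry as $g$.

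We finally show by induction that $\Phi_1,\Phi_2=\Ot(\delta^r)$ can be achieved for every $r\ge1$. For $r=1$ we take $q=q^0+y\one$ and $w=0$. Assume the result for $r$. We first replace $w$ by $w-(P_q\pi\cL_q)^{-1}\Phi_1$. By \eqref{e:Phi}, now $\Phi_1=\Ot(\delta^{r+1})$, while still $\Phi_2=\Ot(\delta^r)$. We then replace $q$ by $q+h$, where $h$ solves \eqref{e:lintoda} with $g=-\Phi_2$. Since $w$ and $q-q^0-y\one$ are $\Ot(\delta)$, this gives $\Phi_2=\Ot(\delta^{r+1})$ and changes $\Phi_1$ by $\Ot(\delta^{r+1})$. Both corrections preserve admissibility.
\end{proof}

\subsection{A change of frame}

Short waves are transported at the speed $\moy{f'(u)}$, which depends on time. To remove this dependence we work with the equation
\begin{equation}\label{e:F}
\cF(V):=\om V+V_{xxx}+f(V)_x-\big(b+\moy{f'(V)}\big)V_x=0,
\end{equation}
where $\omega=\delta\nu$ and $b$ is a constant. Its linearization on functions with zero mean is $D\cF(V)=\om-\cA$, with
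\begin{equation}\label{e:A}
\cA h=\p_x\Big(-h_{xx}+\big(b+\moy{f'(V)}-f'(V)\big)h\Big)+\moy{f''(V)h}\,V_x .
\end{equation}
From now on, \emph{even} and \emph{odd} refer to the reflection $(\theta,x)\mapsto(-\theta,-x)$. We introduce two families of $N$ functions,
\[ T=T(V)=(\p_\theta V,-V_x),\qquad T^+=(\p_\nu V,\p_\mu V). \]

\begin{lemma}\label{l:gauge}
There are $b=b(\nu,\mu)$ and an odd function $\eta(\theta)=\Ot(\delta)$ such that $V(\theta,x)=U(\theta,\eta(\theta),x)$ satisfies
\begin{gather}
V=W(q^0)+\Ot(\delta),\qquad b+\moy{f'(V)}=1+\Ot(\delta),\qquad \cF(V)=\Ot(\delta^M),\label{e:g1}\\
D\cF(V)T=\Ot(\delta^M),\qquad D\cF(V)T^+=-TB+\Ot(\delta^M),\label{e:g2}
\end{gather}
where the matrix $B=\delta(\id+\go(1/L))$ does not depend on $\theta$. Moreover $\|(T,T^+)z\|_{L^2}\ge L^{-C}\delta|z|$ for $z\in\mathbb C^{2N}$.
\end{lemma}

\begin{proof}
The function $a=\moy{f'(U)}$ is even in $\theta$ and independent of $y$. Up to $\Ot(\delta^2)$, the means $\moy{f'(W)}$ and $\moy{f''(W)Y_j}=\moy{(f''(W)-f''(0))Y_j}$ are sums of one-pulse integrals divided by $NL$. They are therefore numbers $a_0,a_1=\go(1/L)$ independent of $q$ and $j$. As $\sum\dot q_j=N\mu+\Ot(\delta)$,
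\[ a=a_0+\delta Na_1\mu+\Ot(\delta^2). \]
We set $\eta=-\delta^{-1}\mathcal Ia=\Ot(\delta)$ and $b=1+\delta\mu-[a]$. Then $\om\eta=[a]-a$ up to a negligible error, and \eqref{e:g1} follows from Proposition~\ref{p:approx} and $\p_yU=-U_x$. Differentiating $\cF(V)=\Ot(\delta^M)$ in $(\theta,x,\nu,\mu)$ gives \eqref{e:g2}, with
\[ B=\begin{pmatrix}\delta\id&0\\ \p_\nu b&\p_\mu b\end{pmatrix},\qquad \p_\nu b=\Ot(\delta^2),\quad\p_\mu b=\delta(1-Na_1)+\Ot(\delta^2). \]

By \eqref{e:ansatz}, $V(\theta,\cdot-y)=W(\tilde q)+\delta\sum\tilde p_jY_j+\Ot(\delta^2)$, with $(\tilde q,\tilde p)=(q^0+y\one,p^0+\mu\one)+\Ot(\delta)$. The Jacobian matrix of $(\tilde q,\tilde p)$ in $(\theta,y,\nu,\mu)$ has a bounded inverse. Multiplying $(T,T^+)$ by this inverse gives the functions $-Z_j+\Ot(\delta)$ and $\delta(Y_j+\Ot(\delta))$. Testing a combination of them against the $Q_j$, and then against the $Z_j$, gives the last claim by \eqref{e:b2}.
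\end{proof}

\section{Spectrum of a frozen train}\label{s:spec}

We now study $\cA$ at a fixed value of $\theta$, beginning with one pulse on the line.

\subsection{Scattering by one solitary wave}

Let $\lambda=\ii\tau$ with $\tau=\xi+\xi^3$. For a potential $g$, the equation $\lambda v=\p_x(-v''+v-gv)$ is a first-order system for $(v,v',v''+gv)$. When $g=0$ its characteristic roots are
\[ r_0=\ii\xi,\qquad r_\pm=-\ii\xi/2\pm\rho,\qquad \rho=\sqrt{1+3\xi^2/4}. \]
Writing $(v,v',v''+gv)=\sum_{a\in\{0,+,-\}}X_a\,(1,r_a,r_a^2)$, we obtain
\begin{equation}\label{e:X}
X'=\big(\diag(r_a)+g\,\mathsf B(\xi)\big)X,\qquad \mathsf B_{ab}=-\frac{r_a}{3r_a^2-1}.
\end{equation}
On the strip $|\Ima\xi|<1/4$ the matrix $\mathsf B$ is holomorphic and $\go(1/(1+|\xi|))$. We denote by $\mathsf e$ the basis vector corresponding to $r_0$.

\begin{lemma}\label{l:embedded}
For $g=f'(Q)$ and real $\xi\ne0$, the only solution of \eqref{e:X} tending to $0$ at both $\pm\infty$ is $X=0$.
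\end{lemma}

\begin{proof}
By conjugation we may assume $\tau>0$. Let $v\neq0$ be such a solution. By Levinson's theorem, $v$ and its derivatives are $\go(e^{-\rho|x|})$. The function $w=\cL v$ satisfies $w'=\lambda v$, hence $\lambda w=\cL w'$. On $x>0$ we use $u=Q(x)\in(0,v^s)$ as a variable and set $H=Q'w''-Q''w'$. Since $\cL Q'=0$,
\[ H_u=-\lambda w,\qquad H_{uu}=-\lambda w'/Q',\qquad H_{uuu}=\ii\tau|Q'|^{-3}H . \]
As $\rho>1$, the functions $H$, $H_u$ and $H_{uu}$ tend to $0$ when $u\to0$. The quantity $\Rel(\bar HH_{uu})-|H_u|^2/2$ is constant, hence zero. So $(|H|^2)_{uu}=3|H_u|^2$ and $(|H|^2)_u\ge0$. Then
\[ \big(\Ima\bar H_uH_{uu}\big)_u=\tfrac12\tau|Q'|^{-3}(|H|^2)_u\ge0,\qquad \big(\Ima\bar HH_u\big)_{uu}=\Ima\bar H_uH_{uu}+\tau|Q'|^{-3}|H|^2 . \]
Since $H\not\equiv0$, it follows that $\Ima\bar HH_u>0$ at $x=0$. At this point $\Ima\bar HH_u=\frac12\tau Q''(0)\,(|w|^2)'(0)$, and therefore $(|w|^2)'(0)<0$. But $\overline{v(-x)}$ is another solution with the same $\lambda$, and it gives the opposite sign.
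\end{proof}

\begin{lemma}\label{l:scat}
There is a smooth real function $\vartheta$, with $\vartheta'$ bounded on $\R$, with the following property. Let $\xi\ne0$ be real, and let $X$ be a bounded solution on $\R$ of \eqref{e:X} with $g=f'(Q)$ and with a source term which is a measure of total mass $\epsilon$. Then the limits $\alpha^\pm=\lim_{\pm\infty}e^{-\ii\xi x}X_0$ satisfy
\[ |\alpha^+-e^{\ii\vartheta(\xi)}\alpha^-|\le C(1+|\xi|^{-C})\epsilon,\qquad \|X\|_{L^\infty}\le C(1+|\xi|^{-C})(|\alpha^-|+\epsilon). \]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Green operator of $\p_x-\diag(r_a)$ which integrates the components $0$ and $-$ from $-\infty$, and the component $+$ from $+\infty$. For real $\xi$ it maps finite measures to bounded functions, uniformly in $\xi$. If $s$ is the source term, then
\begin{equation}\label{e:int}
X=\alpha^-e^{\ii\xi x}\mathsf e+K(\xi)X+\mathcal Gs,\qquad K(\xi)=\mathcal G f'(Q)\mathsf B .
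\end{equation}
On $e^{|x|/2}L^\infty$, the operator $K(\xi)$ is compact, holomorphic in the strip $|\Ima\xi|<1/4$, and of norm $\go(1/(1+|\xi|))$.

For real $\xi$ and $s=0$, the quantity $|\cL v|^2+2\tau\Ima(v'\bar v)$ does not depend on $x$. Its limits at $\pm\infty$ are $(1+\xi^2)(1+3\xi^2)|\alpha^\pm|^2$, so $|\alpha^+|=|\alpha^-|$. With Lemma~\ref{l:embedded}, this shows that $\id-K(\xi)$ is injective for real $\xi\ne0$. By the analytic Fredholm theorem its inverse is meromorphic in the strip, with no real pole except possibly $0$. Its norm is thus at most $C(1+|\xi|^{-C})$ on the real axis.

The transmission coefficient
\[ t(\xi)=1+\int_\R e^{-\ii\xi x}\Big(f'(Q)\mathsf B(\id-K)^{-1}(e^{\ii\xi\cdot}\mathsf e)\Big)_0\,dx \]
is meromorphic in the strip and has modulus $1$ on $\R\setminus\{0\}$, so it has no real pole. It is $1+\go(1/|\xi|)$ for large $\xi$ in the strip. Hence $t=e^{\ii\vartheta}$ on $\R$, with $\vartheta'$ bounded. The estimates follow by solving \eqref{e:int} in the weighted space and inserting the result in its right-hand side.
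\end{proof}

\subsection{A quantization rule}

We define
\[ \Sigma_L=\left\{\ii(\xi+\xi^3);\ \xi\in\R,\ NL\xi+N\vartheta(\xi)\in2\pi\Z\right\}. \]
Since $\vartheta'$ is bounded, the points of this set are at least $1/(NL)$ apart for $L$ large. The set does not depend on the positions of the pulses.

\begin{lemma}\label{l:quant}
Let $q$ be real and bounded, and let $\lambda\in\ii\R$ with $|\lambda|^{\pm1}=\Ot(1)$. Assume that $v\in H^3(\T_L)$, $\|v\|_{H^1}=1$ and $\|(\lambda-\p_x\cL_q)v\|_{L^2}=\Ot(\delta^{1/2})$. Then
\[ \dist(\lambda,\Sigma_L)=\Ot(\delta^{1/2}),\qquad |v(0)|\ge L^{-C}. \]
\end{lemma}

\begin{proof}
The equation gives $\|v\|_{H^3}=\Ot(1)$. So the corresponding $X$ is uniformly $\Ot(1)$, and it solves \eqref{e:X} with $g=f'(W)$ and a source of mass $\Ot(\delta^{1/2})$. Within distance $L/4$ of the points $jL$ we have $g=\go(\delta^{1/2})$. Integrating $X_-$ forward and $X_+$ backward over a length $L/4$ gives $X_\pm(jL)=\Ot(\delta^{1/2})$.

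Let $\alpha_j=e^{-\ii\xi jL}X_0(jL)$. We restrict $X$ to $[(j-1)L,jL]$ and extend it by $\alpha_{j-1}e^{\ii\xi x}\mathsf e$ on the left and by $\alpha_je^{\ii\xi x}\mathsf e$ on the right. The result solves \eqref{e:X} on $\R$ with $g=f'(Q(\cdot-x_j))$ and a source of mass $\Ot(\delta^{1/2})$. By Lemma~\ref{l:scat},
\[ \alpha_j=e^{\ii\vartheta(\xi)}\alpha_{j-1}+\Ot(\delta^{1/2}),\qquad \|X\|_{L^\infty(\T_L)}=\Ot(|\alpha_0|+\delta^{1/2}). \]
Hence $|\alpha_0|\ge L^{-C}$. We conclude with $v(0)=\alpha_0+\Ot(\delta^{1/2})$ and the periodicity condition $e^{\ii\xi NL}\alpha_N=\alpha_0$.
\end{proof}

\subsection{Slow and fast eigenvalues}

In the rest of the paper, operators act on functions with zero mean. The symplectic form is $\beta(u,v)=(\p_x^{-1}u,v)$. The \emph{slow space} is spanned by the $Z_j$ and the $Y_j$, taken at $q=q^0(\theta,\nu)$.

\begin{proposition}\label{p:frozen}
There is $C_1\ge2$ such that, for any $C_0$, the following holds on a thin domain. Consider the disjoint discs of radius $L^{-C_1}/4$ centered at $0$ and at the points $\lambda\in\Sigma_L$ with $L^{-C_1}\le|\lambda|\le2L^{C_0}$.
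\begin{enumerate}[label=\roman*)]
\item These discs contain all the eigenvalues of $\cA$ of modulus at most $L^{C_0}$. Their Riesz projections are holomorphic, and $\Ot(1)$ from $L^2$ to $H^1$. The projection $P_0$ of the central disc has rank $2N$, and the others have rank at most $1$.
\item At real points, these eigenvalues are within $\delta^{1/4}$ of the centers, and $P_0=\id+\Ot(\delta)$ on the slow space.
\item At real points, an eigenvector $\psi$ associated with a non-central disc satisfies $|\psi(0)|\ge L^{-C}\|\psi\|_{H^1}$ and $|\beta(\psi,\bar\psi)|\ge L^{-C}\|\psi\|_{H^1}^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work at a real point. By \eqref{e:b2}, $\beta(Z_i,Z_j)=\Ot(\delta^2)$ and $\beta(Z_i,Y_j)=\sM_{ij}+\Ot(\delta^2)$. So the matrix of $\beta$ on the slow space has an inverse which is $\Ot(1)$. We call its $\beta$-orthogonal the \emph{fast space}. The projection $\Pi$ onto the fast space along the slow one is $\Ot(1)$.

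We claim that
\begin{equation}\label{e:coer}
(\cL_qv,\bar v)\ge L^{-C}\|v\|_{H^1}^2\quad\text{on the fast space.}
\end{equation}
Indeed, write $v=P_qv+\sum a_jZ_j$. The conditions $\beta(Y_j,v)=0$ give $|a|=\Ot(\|P_qv\|_{L^2})$. The conditions $\beta(Z_j,v)=0$ give $(P_qv,Q_j)=\Ot(\delta^2|a|)$. It remains to apply \eqref{e:b4} to $P_qv$ and to use $\cL_qZ_j=\Ot(\delta^2)$.

On the fast space, $\cB^f=\Pi\p_x\cL_q$ satisfies $\beta(\cB^fu,v)=(\cL_qu,v)$. So it is the inverse of the compact skew-adjoint operator which represents $\beta$ in the scalar product \eqref{e:coer}. It has an orthogonal basis of eigenvectors, and its eigenvalues are imaginary, of modulus at least $2L^{-C_1}$ for some $C_1\ge2$. By \eqref{e:b1}, $\p_x\cL_q$ preserves the slow space up to $\Ot(\delta^2)$. Since it is skew for $\beta$, it also preserves the fast space up to $\Ot(\delta^2)$.

Thus Lemma~\ref{l:quant} applies to the eigenvectors of $\cB^f$. Each eigenvalue of modulus at most $3L^{C_0}$ is within $\Ot(\delta^{1/2})$ of a point of $\Sigma_L$. Two of them, counted with multiplicity, cannot be close to the same point. Otherwise a normalized combination of two orthogonal eigenvectors would vanish at $x=0$ and satisfy the assumptions of Lemma~\ref{l:quant}.

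We now define a block triangular operator $\cB$ by
\[ \cB Z_j=0,\qquad \cB Y_j=-Z_j+\moy{f''(W)Y_j}W_x,\qquad \cB v=\cB^fv+\moy{f''(W)v}W_x\quad\text{for $v$ fast}. \]
Since $W_x=\sum Z_j$, its slow block has square zero. By parity $\moy{f''(W)Z_j}=\Ot(\delta^2)$, so \eqref{e:g1} gives $\cA-\cB=\Ot(\delta)$ from $H^1$ to $L^2$.

Let $z=\Ot(1)$ be at distance $d$ from the spectrum of $\cB$. The triangular form shows that $(z-\cB)^{-1}=\Ot(1+d^{-3})$ on $H^1$. The same bound holds from $L^2$ to $H^1$, because $(z-\cB)(1+\p_x^3)^{-1}-\id$ is $\Ot(1)$ from $L^2$ to $H^1$. By a Neumann series, $z-\cA$ is invertible if $d\ge\delta^{1/4}/2$, and the Riesz projections of $\cA$ and $\cB$ for our discs differ by $\Ot(\delta)$. This proves ii), and i) at real points. Outside the discs the resolvent is $\Ot(1)$, so i) extends to a thin domain.

Finally, up to a factor, $\psi=v+\lambda^{-1}\moy{f''(W)v}W_x+\Ot(\delta)$ in $H^1$, where $\cB^fv=\lambda v$ and $\|v\|_{H^1}=1$. We have $W_x(0)=\go(\delta)$, and $W_x$ is $\beta$-orthogonal to $v$, to $\bar v$ and to itself. So iii) follows from Lemma~\ref{l:quant}, from $\lambda\beta(v,\bar v)=(\cL_qv,\bar v)$ and from \eqref{e:coer}.
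\end{proof}

\section{Reduction to a constant coefficient system}\label{s:red}

\subsection{Two classes of matrices}

Let $\xi_j=2\pi j/(NL)$ and $e_j=e^{\ii\xi_jx}$. We identify operators with matrices indexed by $\Z\setminus\{0\}$. Indices with $|j|\le N$ are called \emph{slow}, and the others \emph{fast}. A matrix is \emph{real} if it preserves real functions at real points. It is \emph{even}, or \emph{odd}, if it commutes, or anticommutes, with the reflection of $(\theta,x)$. Thus $\cA$ is real and odd.

\begin{notation}\label{n:mat}
Let coefficients belong to a commutative Banach algebra of functions of $\theta$ and of the parameters. In this section it is the algebra of bounded holomorphic functions on a thin domain. We set
\[ \Big\|\sum_ju_je_j\Big\|_r=\sum_j(1+|j|)^r\|u_j\| . \]
Let $w_{jj}=w'_{jj}=1$ and, for $i\ne j$, let $w_{ij}=\max(|i|,|j|)$ and $w'_{ij}=1/|j|$. We define
\[ |S|_\cS=\sup_j\sum_i(1+|i-j|)\,w_{ij}\|S_{ij}\|,\qquad |R|_\cR=\sup_j\sum_i(1+|i-j|)\,w'_{ij}\|R_{ij}\| . \]
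The norm $|\cdot|_0$ is defined in the same way with $1$ in place of $w_{ij}$.
\end{notation}

One checks that $w_{ij}\le w_{il}w_{lj}$, $w'_{ij}\le w_{il}w'_{lj}$ and $w'_{ij}\le w'_{il}w_{lj}$. So $\cS\subset\cR$ is a Banach algebra, and $|SR|_\cR,|RS|_\cR\le|S|_\cS|R|_\cR$. Matrices of $\cS$ are bounded for $\|\cdot\|_r$ when $|r|\le2$. Matrices of $\cR$ are bounded from $\|\cdot\|_r$ to $\|\cdot\|_{r-1}$ when $r=1,2$. Division by differences of cubes maps $\cR$ to $\cS$, because
\begin{equation}\label{e:cubes}
|i^3-j^3|\ge\frac{i^2+j^2}2,\qquad \frac{w_{ij}}{|i^3-j^3|}\le\frac2{w_{ij}}\le2w'_{ij}\qquad(i\ne j).
\end{equation}
Since $f'(V)-\moy{f'(V)}$ has zero mean, \eqref{e:A} reads
\begin{equation}\label{e:A'}
\cA=\Delta+\cA',\qquad \Delta=\diag\big(\ii(\xi_j^3+b\xi_j)\big),\qquad |\cA'|_\cR\le C\|f'(V)\|_2+C\|V\|_2\|f''(V)\|_2 .
\end{equation}
This bound is the reason for the change of frame.

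We shall construct identities of the form
\begin{equation}\label{e:conj}
D\cF(V)\Psi=\Psi(\om-D-R),\quad\text{that is,}\quad \om\Psi-\cA\Psi+\Psi(D+R)=0 .
\end{equation}
They are understood between $\|\cdot\|_1$ and $\|\cdot\|_{-2}$. For any $S$ and $D'$, such an identity persists when $(\Psi,D,R)$ is replaced by $(\Psi(\id+S),D+D',R_+)$, where
\begin{equation}\label{e:step}
(\id+S)R_+=R-D'+(DS-SD)-\om S+RS-SD' .
\end{equation}

\subsection{Diagonalization at frozen angles}

\begin{lemma}\label{l:diag}
There is a real even matrix $\Psi_0$, with $|\Psi_0^{\pm1}|_\cS=\Ot(1)$, such that
\[ \Psi_0^{-1}\cA\Psi_0=D_0\oplus\diag(d_j)_{|j|>N}, \]
where $D_0=\Ot(1)$ is a block of size $2N$. We set $d_0=0$. There is a negative power $g$ of $L$ such that the following estimates hold, uniformly in the fast index $j$.
\begin{enumerate}[label=\roman*)]
\item $|d_i-d_j|\ge2g|i^3-j^3|$ for $i$ fast or zero, $(d_j-D_0)^{-1}=\Ot(|j|^{-3})$, and $d_j-\Delta_{jj}=\Ot(1)$.
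\item At real points, $|\nabla_{\theta,\nu}d_j|\le gj^2/L$.
\item $\big(j\,\beta(\Psi_0e_j,\Psi_0e_{-j})\big)^{\pm1}=\Ot(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with high frequencies. Let $J$ be an integer, of the size of a large power of $L$. We split the indices into the block $\{|j|\le J\}$ and singletons. We look for $S$ vanishing on the diagonal blocks such that $\cA(\id+S)=(\id+S)(\Delta+D')$ with $D'$ block diagonal. This means that $D'$ is the block diagonal part of $\cA'+\cA'S$ and that
\[ \Delta S-S\Delta=SD'-(\cA'+\cA'S-D'). \]
On the support of $S$ we have $w_{ij}>J$. It follows that $|\cA'S|_0\le|\cA'|_\cR|S|_\cS$ and $|SD'|_0\le|S|_\cS|D'|_\cR$. Since $\Rel b>0$, we have $|\Delta_{ii}-\Delta_{jj}|\ge|\xi_i^3-\xi_j^3|$. By \eqref{e:cubes}, the inverse of $S\mapsto\Delta S-S\Delta$ has norm $\go(L^3)$ from $\cR$ to $\cS$, and norm $\go(L^3/J)$ from $|\cdot|_0$ to $\cS$.

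For $J$ large, a contraction argument thus gives a real even solution, with $|S|_\cS+|D'|_\cR\le L^C$ and $C$ independent of $J$. Along any chain of indices from $i$ to $j$, the weight $w_{ij}$ is at most the largest weight of a link. Hence $|S^r|_\cS\le|S|_\cS(|S|_\cS/J)^{r-1}$, and $(\id+S)^{-1}=\Ot(1)$ in $\cS$. For $|j|>J$ we set $\Psi_0e_j=(\id+S)e_j$ and $d_j=\Delta_{jj}+D'_{jj}$. For $J$ large, these $d_j$ have modulus at least $1$ and satisfy i) among themselves.

The remaining block has dimension $2J$ and norm $\Ot(1)$, so Proposition~\ref{p:frozen} describes its spectrum. It has $2N$ eigenvalues in the central disc and $2J-2N$ simple eigenvalues in other discs. We label the latter $d_j$, $N<|j|\le J$, with $d_{-j}=\bar d_j$ at real points. We take for $\Psi_0e_j$ the eigenvector whose value at $x=0$ is $1$. By Proposition~\ref{p:frozen}~iii), it is well defined, holomorphic and $\Ot(1)$ on a thin domain. By simplicity, both its conjugate and its reflection equal $\Psi_0e_{-j}$. For $1\le j\le N$ we set
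\[ \Psi_0\cos(\xi_jx)=P_0(Y_j+Y_{1-j}+Z_j-Z_{1-j}),\qquad \Psi_0\sin(\xi_jx)=P_0(Y_j-Y_{1-j}+Z_j+Z_{1-j}). \]
The functions in parentheses are real, respectively even and odd, and they form a basis of the slow space.

By construction $\Psi_0=(\id+S)(\Xi\oplus\id)$ with $\Xi$ of size $2J$. The bounds on the eigenvectors and on the Riesz projections show that the entries of $\Xi^{\pm1}$ are $\Ot(1)$. Since $J=\Ot(1)$, we get $|\Psi_0^{\pm1}|_\cS=\Ot(1)$.

To finish i), assume that one index is at most $J$ in modulus. If the other exceeds a suitable power of $L$, its eigenvalue dominates. Otherwise both indices are $\Ot(1)$ and the eigenvalues lie in distinct discs. The bound on $(d_j-D_0)^{-1}$ follows in the same way, with Cramer's rule. This fixes $g$.

For $|j|$ above a further power of $L$, ii) follows from $\nabla d_j=\Ot(|j|)$, and iii) follows from $\|\Psi_0e_j-e_j\|_0=\Ot(1/|j|)$. For the other indices we use Proposition~\ref{p:frozen} with a larger $C_0$. It gives iii) at real points, hence on a thin domain. It also shows that at real points $d_j$ stays within $\delta^{1/4}$ of a constant. Since its second derivatives are $\Ot(1)$, interpolation gives $\nabla d_j=\Ot(\delta^{1/8})$, which proves ii).
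\end{proof}

\subsection{Elimination of the angles}

We call \emph{normal form} a matrix $D$, independent of $\theta$, such that
\[ De_j=\ii\Omega_je_j\quad(|j|>N),\qquad D\sin(\xi_jx)=0,\quad D\cos(\xi_jx)=\sum_{i=1}^NB_{ij}\sin(\xi_ix)\quad(1\le j\le N), \]
where $B$ and $\Omega_j=-\Omega_{-j}$ are real for real parameters. We set $\Omega_0=0$.

\begin{proposition}\label{p:red}
The identity \eqref{e:conj} holds with a normal form $D$ and a real even matrix $\Psi$ such that $\Psi\sin(\xi_jx)=T_j$ for $1\le j\le N$. The matrix $B$ is that of Lemma~\ref{l:gauge}. On the part of a thin domain where all imaginary parts are less than $\delta^2$,
\[ |\Psi^{\pm1}|_\cS=\Ot(\delta^{-1}),\qquad |R|_\cS=\Ot(\delta^{M-1}). \]
At real points, $|\Omega_i-\Omega_j|\ge g|i^3-j^3|$ and $|\nabla_\nu\Omega_j|\le2gj^2/L$.
\end{proposition}

\begin{proof}
\emph{Adiabatic iteration.} With $\Psi_0$, the identity \eqref{e:conj} holds with $D=D_0\oplus\diag(d_j)$ and $R=-\Psi_0^{-1}\om\Psi_0$, which is $\Ot(\delta)$ in $\cS$. Assume that $|R|_\cS=\Ot(\delta^r)$. Let $D'$ be the block diagonal part of $R$, the blocks being now the set of slow indices and the fast singletons. By Lemma~\ref{l:diag}~i), we can solve $DS-SD=D'-R$ at each $\theta$, with $|S|_\cS=\Ot(\delta^r)$. Since $\omega=\go(\delta)$, \eqref{e:step} gives $|R_+|_\cS=\Ot(\delta^{r+1})$.

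After $M-1$ steps we obtain a real even matrix $\Psi_1=\Psi_0+\Ot(\delta)$, with a remainder $\Ot(\delta^M)$. The blocks have changed by $\Ot(\delta)$ and we keep their names. For $j$ fast, $\psi_j=\Psi_1e_j$ satisfies
\begin{equation}\label{e:psi}
\om\psi_j=\cA\psi_j-d_j\psi_j+\varrho_j,
\end{equation}
where the $\varrho_j$ are columns of a matrix which is $\Ot(\delta^M)$ in $\cS$.

We shall use the following observation. Assume that $\zeta=\Ot(1)$ solves $\om\zeta\pm d_j\zeta=\Ot(\delta^M)$. Dividing by $d_j$ and substituting the equation into itself $M$ times gives $\zeta=\Ot(\delta^M)$. This is uniform in $j$, and it applies to sequences $(\zeta_j)$ measured in $\|\cdot\|_2$.

\emph{The slow block.} By \eqref{e:g2}, the observation applies to the fast components of $\Psi_1^{-1}T$, and then to those of $\Psi_1^{-1}T^+$. They are therefore $\Ot(\delta^M)$. By the last claim of Lemma~\ref{l:gauge}, the slow components of $\Psi_1^{-1}(T,T^+)$ form a matrix whose inverse is $\Ot(\delta^{-1})$. Let $\Psi_2$ have the same fast columns as $\Psi_1$, and map $\sin(\xi_jx)$ to $T_j$ and $\cos(\xi_jx)$ to $T_j^+$. Then $\Psi_1^{-1}\Psi_2$ is block triangular, $|\Psi_2|_\cS=\Ot(1)$ and $|\Psi_2^{-1}|_\cS=\Ot(\delta^{-1})$.

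\emph{The fast modes.} We obtain $\Psi$ from $\Psi_2$ by multiplying each fast column by $e^{\varphi_j}$, and we define
\[ \varphi_j=\delta^{-1}\mathcal Id_j,\qquad \ii\Omega_j=[d_j]. \]
At real points $d_{-j}(\theta)=\overline{d_j(\theta)}=-d_j(-\theta)$. So $\Omega_j$ is real and $\Psi$ is real and even. The bounds on $\Omega_j$ follow from Lemma~\ref{l:diag}~i) and~ii). By \eqref{e:I}, \eqref{e:g2} and \eqref{e:psi}, the proposition is proved once we know that $e^{\pm\varphi_j}=\Ot(1)$, uniformly in $j$. Since $\Delta$ does not depend on $\theta$, we have $\varphi_j=\Ot(\delta^{-1})$, and $\varphi_j$ varies by $\Ot(\delta)$ over distances $\delta^2$. It is thus enough to show that $|\Rel\varphi_j|\le C\ln L$ at real points.

For this we use the Hamiltonian structure. Linearizing the identity $(\cF(V),V)=\frac12\om(V,V)$ in the direction $\psi_j$ gives
\[ \om(V,\psi_j)+d_j(V,\psi_j)=(\varrho_j,V)+(\cF(V),\psi_j)=\Ot(\delta^M). \]
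By the observation, $\beta(V_x,\psi_j)=(V,\psi_j)=\Ot(\delta^M)$. In a matrix of norm $1$ in $\cS$, the off-diagonal entries of column $j$ add up to at most $1/|j|$. Therefore $\moy{f''(V)\psi_j}=\Ot(1/|j|)$ and $\beta(\varrho_j,\psi_{-j})=\Ot(\delta^M/|j|)$.

Let $n_j=j\beta(\psi_j,\psi_{-j})$. Then $n_j^{\pm1}=\Ot(1)$ by Lemma~\ref{l:diag}~iii). At real points $n_j$ is purely imaginary, so it has a single-valued logarithm. Apart from its rank-one term, $\cA$ is skew for $\beta$. So \eqref{e:psi} gives
\[ \om n_j+(d_j+d_{-j})n_j=\Ot(\delta^M). \]
Dividing by $n_j$ and applying $\delta^{-1}\mathcal I$, we get at real points
\[ 2\Rel\varphi_j=\varphi_j+\varphi_{-j}=\big[\ln|n_j|\big]-\ln|n_j|+\Ot(\delta^{M-1})=\go(\ln L).\qedhere \]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We set $\mu=0$ and let $\omega=\delta\nu$ vary in the real ball $\cU$ with center $\delta\nu_0$ and radius $\delta L^{-C}$. We apply Theorem~\ref{t:kam} to the objects given by Lemma~\ref{l:gauge} and Proposition~\ref{p:red}, with $\sigma=\delta^2/2$ and $r_*=\sup_\cU|\omega|$, which is of order $\delta$. By Cauchy's inequalities, passing from holomorphic bounds to the norms of the appendix costs a factor $C\delta^{-2n-3}$. The function $V$ takes its values in a fixed compact subset of the domain of holomorphy of $f$. Moreover $\Lip_\omega\Omega_j\le2gj^2/(\delta L)$. So for $L$ large the assumptions hold with
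\[ \Lambda=\delta^{-2n-5},\qquad \ve=\Lambda\delta^M, \]
provided $M$ is large in terms of $N$.

We obtain an exact solution $V_\infty$ of \eqref{e:F}, except for a set of values of $\nu$ of measure $\go(\delta^{-n}/\Lambda)=\go(\delta^{n+5})$. The set $\cK_\gamma$ is covered by $\Ot(1)$ balls of radius $L^{-C}$ centered in $\cK_\gamma$. This defines $\mathcal C_L$ and gives the measure estimate. The function $V_\infty$ is analytic in $\theta$, and it is smooth in $x$ by a bootstrap on \eqref{e:F}.

Let $a_\infty=\moy{f'(V_\infty)}$ and $c=b+[a_\infty]$. Let $\eta_\infty$ be the odd solution of $\om\eta_\infty=[a_\infty]-a_\infty$, which exists by \eqref{e:mel}. Then $|c-1|$, $|\eta_\infty-\eta|$ and $\|V_\infty-V\|_{H^2}$ are at most $\Lambda^{C}\ve$, with $C$ depending only on $N$. We choose $M$ so that this is less than $\delta^2$. We set
\[ U_\infty(\theta,x)=V_\infty(\theta,x+\eta_\infty(\theta)). \]
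Then $u(t,x)=U_\infty(\theta_0+\omega t,x-ct)$ equals $V_\infty(\theta_0+\omega t,x-X(t))$ with $X'=b+a_\infty$, so it solves \eqref{gkdv}. Since $U_\infty=W(q^0)+\Ot(\delta)$ in $H^1$, this proves i) and ii).

Let $h$ be a solution with zero mean of the linearized equation. By density we may assume that it is smooth. Let $h_1(t,x)=h(t,x+X(t))$, and let $\alpha'=\moy{f''(V_\infty)h_1}$ with $\alpha(0)=0$. Then $h_2=h_1+\alpha\,\p_xV_\infty$ solves $\p_th_2=\cA(V_\infty)h_2$, and $z=\Psi_\infty^{-1}h_2$ solves $z'=D_\infty z$. Matrices of $\cS$ are bounded on $H^1$, because their off-diagonal part is Hilbert--Schmidt. The group $e^{tD_\infty}$ is bounded modulo the span of the slow sines, and $\Psi_\infty$ maps this span onto that of $T(V_\infty)$. This proves iii).
\end{proof}

\appendix
\section{A Newton scheme with polynomial losses}\label{s:kam}

\subsection{The general statement}

Let $\cU$ be a ball contained in $\{\omega\in\R^n;\ |\omega|\le r_*\}$. We use Notation~\ref{n:mat} with the algebra norm
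\[ \|a\|=\sum_{k\in\Z^n}e^{\sigma|k|}\big(\sup|a_k|+\Lip a_k\big), \]
where the Fourier coefficients $a_k$ are functions of $\omega$ on $\cU$ or on a subset of $\cU$. The real constant $b$ in \eqref{e:F} is a given function of $\omega$. The indices of $\Omega_j$ are fast or zero.

\begin{theorem}\label{t:kam}
There is $C_*$, depending only on $N$, with the following property. Let $L\ge1$, $\sigma\le1$ and $r_*\le g\le1$, and let $\Lambda\ge2$ be an upper bound for $L$, $\sigma^{-1}$, $r_*^{-1}$ and $\|b\|$. Assume that:
\begin{enumerate}[label=\roman*)]
\item $V$ is real and even, $\moy V$ does not depend on $\theta$, $\|V\|_2\le\Lambda$, and $\|f^{(l)}(V)\|_2\le l!\,\Lambda^{l+1}$ for all $l$;
\item \eqref{e:conj} holds with $\Psi$ real and even and $D$ a normal form, and $|\Psi^{\pm1}|_\cS,\|B^{\pm1}\|\le\Lambda$;
\item $\Psi\sin(\xi_jx)=T_j(V)$ for $1\le j\le N$;
\item $|\Omega_j|\le\Lambda|j|^3$, $|\Omega_i-\Omega_j|\ge g|i^3-j^3|$ and $\Lip\Omega_j\le gj^2/(100r_*)$;
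\item $\|\cF(V)\|_1+|R|_\cR\le\ve\le\Lambda^{-2C_*}$.
\end{enumerate}
Then there is a Borel set $\cU_\infty\subset\cU$, with $|\cU\setminus\cU_\infty|\le C_*/\Lambda$, on which there are $V_\infty$, $\Psi_\infty$ and a normal form $D_\infty$ such that $\cF(V_\infty)=0$ and \eqref{e:conj} holds with $R=0$. For the width $\sigma/2$,
\[ \|V_\infty-V\|_2+|\Psi_\infty^{\pm1}-\Psi^{\pm1}|_\cS\le\Lambda^{C_*}\ve . \]
The matrix $\Psi_\infty$ maps the span of the slow sines onto that of $T(V_\infty)$. Finally, the frequencies of $D_\infty$ satisfy, with $\gamma_0=1/(8\Lambda)$,
\begin{equation}\label{e:mel}
|\omega\cdot k+\Omega_i-\Omega_j|\ge\gamma_0\,\frac{1+|i^3-j^3|}{(1+|k|)^{n+2}}\qquad\text{whenever }(k,i-j)\ne0 .
\end{equation}
\end{theorem}

\subsection{The iteration}

At step $l\ge0$ the width is $\sigma(1+2^{-l})/2$ and the error in v) is at most $\ve_l$. We denote by $K$ various quantities of the form $(2^l\Lambda)^C$, with $C$ depending only on $N$. We assume inductively that $V$, $\Psi^{\pm1}$, $B$ and each $\Omega_j$ have moved by at most $\Lambda^C\ve$ from their initial values. In particular the bounds in ii) and iv) hold up to a factor $2$. By Taylor's formula, the first few derivatives of $f$ at $V$ are bounded by a power of $\Lambda$.

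\subsubsection{Exclusion of parameters}

We keep the values of $\omega$ for which the current frequencies satisfy \eqref{e:mel} with $\gamma_l=2^{-l}\gamma_0$ in place of $\gamma_0$. Since $\gamma_l\le g/8$, the conditions with $k=0$ hold by iv). Let $k\neq0$. If the condition fails somewhere for a pair $i\ne j$, then
\[ |i^3-j^3|\le4r_*|k|/g\le4|k| . \]
By \eqref{e:cubes} there are $\go(|k|)$ such pairs, and for each of them
\[ \Lip(\Omega_i-\Omega_j)\le\frac g{50r_*}(i^2+j^2)\le\frac{|k|}2 . \]
The pairs $i=j$ give one more condition. In all cases, on each line parallel to $k$, the difference quotients of $\omega\cdot k+\Omega_i-\Omega_j$ are at least $|k|/2$. So each condition removes a measure $\go(\gamma_l|k|^{-n-2})$. Summing over the pairs and over $k$, step $l$ removes a measure $\go(\gamma_l)$.

On the remaining set, the inverse of $\omega\cdot k+\Omega_i-\Omega_j$ and its Lipschitz constant are at most $K(1+|k|)^{2n+5}/(1+|i^3-j^3|)$. The power of $|k|$ is absorbed into $K$ by a loss of width $2^{-l}\sigma/16$. Each step uses at most four such losses.

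\subsubsection{Correction of the torus}

The function $\Psi^{-1}\cF(V)$ is real and odd. We solve
\[ (\om-D)z=-\Psi^{-1}\cF(V) \]
in Fourier series. For the fast components we divide by $\ii(\omega\cdot k-\Omega_j)$. For the slow components with $k\ne0$, we use that the slow block of $D$ has square zero. For $k=0$, the slow part of the right-hand side is a combination of sines, so it has a preimage among the cosines, given by $B^{-1}$. We obtain a real even solution with $\|z\|_2\le K\ve_l$.

Let $V_+=V+\Psi z$. By \eqref{e:conj}, $\cF(V)+D\cF(V)\Psi z=-\Psi Rz$. The nonlinear part of $\cF$ is analytic from $\|\cdot\|_2$ to $\|\cdot\|_1$. Hence
\[ \|\cF(V_+)\|_1\le K\ve_l^2 . \]
At $V_+$, \eqref{e:conj} holds with $R$ replaced by $R'=R+\Psi^{-1}(\cA(V_+)-\cA(V))\Psi$. This matrix is real and odd. As in \eqref{e:A'}, $|R'|_\cR\le K\ve_l$.

\subsubsection{Correction of the frame}

Let $D'$ consist of the slow block and the fast diagonal of $[R']$. We solve
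\[ \om S-(DS-SD)=R'-D' . \]
For each Fourier mode and each pair of blocks, the operator to invert is one of the divisors of \eqref{e:mel}, multiplied by $\ii$, plus a nilpotent operator of order at most $3$. By \eqref{e:cubes}, we get a real even solution with $|S|_\cS\le K\ve_l$. By \eqref{e:step}, the identity \eqref{e:conj} holds at $V_+$ with $\Psi_+=\Psi(\id+S)$, with $D+D'$, and with a remainder $R_+$ such that $|R_+|_\cR\le K\ve_l^2$.

The constant matrix $D+D'$ is real and odd. So its fast entries are imaginary, and its slow block exchanges sines and cosines. It is a normal form except for the part $B^\flat$ which maps sines to cosines. To estimate $B^\flat$, let $\zeta=\Psi_+^{-1}T(V_+)$. Differentiating $\cF(V_+)$ in $(\theta,x)$ gives
\[ (\om-D-D')\zeta=R_+\zeta+\Psi_+^{-1}(\p_\theta,-\p_x)\cF(V_+), \]
and the right-hand side is at most $K\ve_l^2$ in $\|\cdot\|_0$. Since $\zeta$ is odd, the slow part of $[\zeta]$ consists of combinations of sines. Their matrix $\Theta$ satisfies $\|\Theta-\id\|\le1/2$, by iii) and the induction hypothesis. Averaging the last equation gives $\|B^\flat\Theta\|\le K\ve_l^2$, hence $\|B^\flat\|\le K\ve_l^2$. We move $B^\flat$ into the remainder, which restores the normal form.

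\subsubsection{Convergence}

We have shown that $\ve_{l+1}=(2^l\Lambda)^C\ve_l^2$ is admissible, and that the corrections at step $l$ are at most $(2^l\Lambda)^C\ve_l$. For $C_*$ large, the errors tend to zero and the corrections add up to at most $2\Lambda^C\ve$. This closes the induction and gives $V_\infty$, $\Psi_\infty$ and $D_\infty$ with the stated bounds. We make one last exclusion, as above, to impose \eqref{e:mel} on the limiting frequencies. The total excluded measure is $\go(\gamma_0)$.

In the limit, $\zeta=\Psi_\infty^{-1}T(V_\infty)$ solves $(\om-D_\infty)\zeta=0$. By \eqref{e:mel}, it is independent of $\theta$ and has only slow components. It is therefore the family of slow sines multiplied by the invertible matrix $\Theta$. This completes the proof of Theorem~\ref{t:kam}.\qed

\end{document}
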